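\documentclass[11pt]{article}
\usepackage[textwidth=5.7in,textheight=9in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{plain}[theorem]{}
\newtheorem*{notes}{Notes}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Motives over finite fields and the continuous cohomology of the
generic point}
\author{Claude}
\date{Autonomous unpublished manuscript}
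\maketitle

\begin{abstract}
A motive of weight $-s$ over a finite field acquires algebraic cycles over
extension fields, and these have classes in continuous $l$-adic cohomology.
We prove that, for motives of abelian type, all these classes are zero when
$s\geq 8$, for every extension field and every $l\neq p$. Under the
conjectures of Tate and Beilinson this holds for all motives, whereas for
$s\leq 4$ the class map is injective over finitely generated fields. Thus
continuous cohomology detects all of Beilinson's ring of correspondences at
the generic point in dimension at most four, and none of it in dimension at
least eight.
\end{abstract}

\tableofcontents

\subsubsection*{Introduction}

One expects the algebraic cycles on a variety over a finitely generated field
to be governed by Galois cohomology. Jannsen (1994, \S2) made this precise by
asking whether the class map
\[
\cl\colon CH^j(X)\longrightarrow H^{2j}_{\mathrm{cont}}(X,\Z_l(j))
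\]
is injective with rational coefficients when $X$ is smooth and projective over
such a field. If so, the Hochschild--Serre spectral sequence would provide the
filtration of Bloch and Beilinson (see also Raskind 1995). The map is known to
fail to be injective on torsion (Scavia and Suzuki 2022; Colliot-Th\'el\`ene
and Scavia 2022; Kahn 2023).

The natural test case is that of a variety $X$ over a finite field $k$,
regarded over an extension $F$ of $k$, because there the conjectures predict
the Chow groups completely. Assuming that the Tate conjecture holds and that
rational and numerical equivalence agree, Milne and Ramachandran (2009)
describe the motivic complexes over $k$, and they compute Beilinson's ring
$A(X)$ of correspondences at the generic point, which is a quotient of
$CH_0(X_{k(X)})_\Q$, from the Frobenius eigenvalues of $X$.

We show that Galois cohomology sees only a bounded number of the steps of the
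Bloch--Beilinson filtration on $CH^*(X_F)$, whatever the dimension of $X$ and
the field $F$. The external product of any eight divisors of degree zero, on
curves defined over $k$, has class zero for every $l\neq p$ (Theorem
\ref{eight}), although it may have infinite order (\ref{example}). Hence
Jannsen's question has a negative answer even for a power of an elliptic curve
over $\F_p$, and one cycle with integer coefficients serves for all $l$. More
generally, for a variety whose motive is of abelian type, the class map is
zero on the $s$th graded piece of the filtration for all $s\geq 8$, in every
codimension (Theorem \ref{vanish}). In the other direction, the two
conjectures imply that it is injective on the pieces with $s\leq 4$, and that
Jannsen's question has a positive answer for all varieties over fields of
transcendence degree at most three over $\F_p$ (Theorem \ref{inject}). Theorem
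\ref{ring} states the outcome for $A(X)$.

Sections 1 and 2 use no conjecture. Section 3 uses the recent proof of the
Tate conjecture for abelian varieties over finite fields. We have not been able
to decide the cases $s=5,6,7$ in general, and we prove nothing in
characteristic zero.

\subsubsection*{Notations}

Throughout, $\F$ is an algebraic closure of $\F_p$, $k=\F_q$ is a finite
subfield, and $l\neq p$. We let $G=\Gal(\F/k)$, with arithmetic Frobenius
element $\sigma$, and we let $\varpi=\sigma^{-1}$. For a $k$-scheme $Y$,
$\bar Y=Y\otimes_k\F$. A \emph{curve} is smooth, projective, and geometrically
connected. An algebraic number $\alpha$ is \emph{divisible by} $q$ if
$\alpha/q$ is an algebraic integer.

Cohomology with coefficients in a $\Z_l$-sheaf $T$ always means the continuous
\'etale cohomology of Jannsen (1988), which agrees with pro-\'etale cohomology
(Bhatt and Scholze 2015, 5.6). Thus there is an exact sequence
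\begin{equation}\label{milnor}
0\to{\varprojlim}^1 H^{i-1}(Y,T/l^n)\to H^i(Y,T)\to
\varprojlim H^i(Y,T/l^n)\to 0 .
\end{equation}
We put $H^i(Y,T\otimes\Q)=H^i(Y,T)\otimes\Q$. For $Y$ of finite type over $k$
or $\F$ these are the usual groups, and they are finitely generated over $\Z_l$
(resp.\ $\Q_l$). When $Y$ is smooth over $k$, the eigenvalues of $\varpi$ on
$H^i(\bar Y,\Q_l)$ are algebraic integers (de Jong 1996 and the Gysin sequences
reduce this to the projective case).

\emph{Motive} means Chow motive with $\Q$-coefficients. For a motive
$M=(X,\pi,j)$ over $k$ and a field $F\supset k$, we let
$CH(M_F)=\pi CH^j(X_F)_\Q$. We say that $M$ has \emph{weight} $-s$ if
$\pi H^i(\bar X,\Q_l(j))=0$ for $i\neq 2j-s$, and we then write $V(M)$ for the
remaining group. In this case the Leray spectral sequence identifies
$\pi H^{2j}(X\times B,\Q_l(j))$ with $H^s(B,V(M))$, both for smooth
$k$-varieties $B$ and for $B=\Spec F$. The class map becomes a map
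\[
\cl\colon CH(M_F)\longrightarrow H^s(F,V(M)),
\]
which is functorial in $M$ and $F$. The $s$th graded piece of the
Bloch--Beilinson filtration on $CH^j(X_F)_\Q$ corresponds to
$M=h^{2j-s}(X)(j)$.

We cite Milne and Ramachandran 2009 as MR. By \emph{hypothesis} (TB) we mean
the assumption of MR, \S6: for all smooth projective varieties over $k$, the
Tate conjecture holds and rational equivalence equals numerical equivalence
with $\Q$-coefficients. It is in force only where we say so.

\section{Classes that vanish at the generic point}

Over $\F$ we omit Tate twists unless a Galois action is involved. A cohomology
class with torsion coefficients on an irreducible variety is
\emph{generically zero} if it vanishes on some nonempty open subset.

\begin{plain}\label{facts}
We shall use the following two results.

(a) Let $L$ be a field containing $\F$. The norm residue theorem (Voevodsky
2011) shows that the maps $H^i(L,\Z/l^{n+1})\to H^i(L,\Z/l^n)$ are surjective
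for all $i$ and $n$. It follows that $H^i(L,\Z_l)=\varprojlim H^i(L,\Z/l^n)$,
that this group is torsion-free, and that
$H^i(L,\Z/l^n)\to H^i(L,\Q_l/\Z_l)$ is injective.

(b) Let $Y$ be a smooth irreducible quasi-projective variety over $\F$. A
generically zero class in $H^i(Y,\Z/l^n)$ vanishes on an open neighbourhood of
any given finite set of points of the scheme $Y$ (Bloch and Ogus 1974;
Colliot-Th\'el\`ene, Hoobler, and Kahn 1997, \S2). In particular, its pull-back
to any field-valued point is zero.
\end{plain}

The purpose of this section is to prove the next statement.

\begin{proposition}\label{four}
Let $C_1,\dots,C_4$ be curves over $\F$, and let $a_i\in H^1(C_i,\Z_l)$. For
every $n$, the class $a_1\otimes a_2\otimes a_3\otimes a_4$ is generically zero
in $H^4(C_1\times\dots\times C_4,\Z/l^n)$.
\end{proposition}

\subsection*{Two sources of generically zero classes}

\begin{lemma}\label{torsion}
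Let $Y$ be a product of three curves over $k$, and let
$\Lambda=H^3(\bar Y,\Z_l(2))$. Let $z\in CH^2(Y)$ be a torsion element, and let
$c$ be a cocycle representing its class in
$H^1(G,\Lambda)\subset H^4(Y,\Z_l(2))$. Then
\[
(\sigma-1)^{-1}c(\sigma)\in\Lambda\otimes\Q_l/\Z_l=H^3(\bar Y,\Q_l/\Z_l(2))
\]
is generically zero.
\end{lemma}

\begin{proof}
The cohomology of $\bar Y$ is torsion-free, and $\sigma-1$ is invertible on
$\Lambda\otimes\Q$ because this space has weight $-1$. Thus the statement makes
sense. There is a closed surface $Z\subset Y$ that contains the support of a
representative of $z$ and on which a multiple of that representative is
rationally equivalent to zero. Its class in $H^4_Z(Y,\Z_l(2))$ is then torsion,
and so it is the Bockstein of an element of $H^3_Z(Y,\Q_l/\Z_l(2))$. Let $u$ be
the image of this element in $(\Lambda\otimes\Q_l/\Z_l)^G$. It vanishes off
$\bar Z$. Up to sign, the Bockstein map is compatible with the connecting map
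$\delta\colon(\Lambda\otimes\Q_l/\Z_l)^G\to H^1(G,\Lambda)$, and so
$\delta(u)=\pm[c]$. But $\delta$ is bijective, with inverse
$[c]\mapsto(\sigma-1)^{-1}c(\sigma)$.
\end{proof}

\begin{lemma}\label{contract}
Let $C$ be a curve and $S$ a connected smooth projective surface over $\F$. Let
$v_i\in H^1(C,\Z/l^n)$ and $x_i\in H^2(S,\Z/l^n)$. If $u=\sum v_i\otimes x_i$
is generically zero on $C\times S$, then
\[
w=\sum\nolimits_{i,j}(v_i\cdot v_j)\,x_i\otimes x_j
\]
is generically zero on $S\times S$.
\end{lemma}

\begin{proof}
Choose a proper closed subset $Z$ of $C\times S$ off which $u$ vanishes. It
contains $\{c\}\times S$ for only finitely many $c$. By (\ref{facts}b), $u$
also vanishes off a proper closed subset $Z'$ that contains none of these
fibres. On $C\times S\times S$, the class
$p_{12}^*u\cup p_{13}^*u=[\mathrm{pt}]\otimes w$ vanishes off
$W=Z\times_CZ'$. The fibres $Z_c\times Z'_c$ of $W\to C$ all have dimension at
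most $3$, and almost all have dimension at most $2$. Hence $\dim W\leq 3$, and
the image of $W$ in $S\times S$ is closed with nonempty complement $\Omega$.
As $[\mathrm{pt}]\otimes w$ vanishes on $C\times\Omega$, the K\"unneth formula
shows that $w$ vanishes on $\Omega$.
\end{proof}

\subsection*{A pencil of curves}

\begin{plain}\label{pencil}
Let $D$ be a curve of genus $g\geq 1$ over $k$ with a rational point $o$. Let
$S=D\times D$, and let
\[
P=H^1(\bar D,\Z_l)\otimes H^1(\bar D,\Z_l)\subset H^2(\bar S,\Z_l).
\]
Embed $S$ in projective space by a large multiple of $o\times D+D\times o$.
Then $P$ is orthogonal to the hyperplane class. After enlarging $k$, we can
choose a Lefschetz pencil of hyperplane sections of genus $>2g$ having a
rational base point (SGA 7, XVII). Let $\cC\to U$ be its restriction to an
affine open $U\subset\mathbb{P}^1$ over which it is smooth, let
$\rho\colon\cC\to S$ be the natural map, and let $e$ be the section defined by
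the base point.

Let $C$ be the geometric generic fibre, and put
\[
\Pi=\pi_1(U),\quad \Pi^g=\pi_1(\bar U),\quad H=H^1(C,\Z_l),\quad
\Lambda=H^3(C\times S,\Z_l(2)).
\]
There is an orthogonal decomposition of $\Pi$-modules
$H_\Q=H^1(\bar S,\Q_l)\oplus V$, where $V$ is spanned by the vanishing cycles
(Deligne 1980, 4.3.9). Our condition on the genus says that $V\neq 0$. The
vanishing cycles are conjugate up to sign, and the image of $\Pi^g$ in $\Sp(V)$
is open (Deligne 1974, \S5, especially 5.10; as the fibres have odd dimension,
this includes $p=2$). In particular, no vanishing cycle is zero, and so all
members of the pencil are irreducible.

Let $\varepsilon_D=\Delta-o\times D-D\times o$ be the projector onto $h^1(D)$,
and let $\varepsilon_\cC$ be the relative correspondence on $\cC/U$ defined by
the same formula using $e$. Define
\[
z=(\varepsilon_\cC\times\varepsilon_D\times\varepsilon_D)_*
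[\text{graph of }\rho]\in CH^2(\cC\times S).
\]
On a geometric fibre the three projectors together annihilate $H^4$. Hence the
Leray spectral sequence attaches to $z$ a class in
$H^1(U,\Lambda)=H^1(\Pi,\Lambda)$. We fix a continuous cocycle
$c\colon\Pi\to\Lambda$ representing it. We regard $V\otimes P$ as a
$\Pi$-stable subspace of $\Lambda_\Q$.
\end{plain}

\begin{lemma}\label{soule}
For every closed point $t$ of $U$, the restriction $z_t\in CH^2(C_t\times S)$
of $z$ is torsion.
\end{lemma}

\begin{proof}
This is the argument of Soul\'e 1984. Let $Q$ be the order of $k(t)$. The
Frobenius endomorphism of $C_t\times S$ over $k(t)$ acts on $CH^2$ as $Q^2$.
The endomorphism algebra of $h^1$ of a curve is that of its Jacobian, and so
the Frobenius endomorphism of $h^1(C_t)\otimes h^1(D)\otimes h^1(D)$ is killed
by a rational polynomial whose roots have absolute value $Q^{3/2}$. As $z_t$
belongs to this summand, it is zero in $CH^2(C_t\times S)_\Q$.
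\end{proof}

Let $\Pi_0$ be the kernel of the action of $\Pi^g$ on $\Lambda$. The
restriction of $c$ to $\Pi_0$ is a $\Pi^g$-equivariant continuous homomorphism,
and so $c(\Pi_0)$ is a $\Pi^g$-stable $\Z_l$-submodule of $\Lambda$.

\begin{lemma}\label{kummer}
The module $c(\Pi_0)$ contains an open subgroup of $V\otimes P$.
\end{lemma}

\begin{proof}
Let $x\in P_\Q$. Then $\rho^*x$ has degree zero on the fibres, and so, $U$
being affine, it lies in the subspace $H^1(\bar U,H_\Q)$ of
$H^2(\bar\cC,\Q_l)$. We claim that its component in $H^1(\bar U,V)$ is nonzero
if $x\neq0$. The other component lies in
$H^1(\bar U,\Q_l)\otimes H^1(\bar S,\Q_l)$, which has weight $3$, whereas $P$
has weight $2$; therefore that component is zero. Let $\tilde S$ be the blow-up
of $\bar S$ at the base points. Because all fibres are irreducible, the kernel
of $H^2(\tilde S,\Q_l)\to H^2(\bar\cC,\Q_l)$ is spanned by the class of a
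fibre. This has degree $1$ on an exceptional curve, while the pull-back of $x$
has degree $0$. The claim follows.

As a $\Pi^g$-module, $\Lambda_\Q$ is the direct sum of
$V\otimes H^2(\bar S,\Q_l)$ and a trivial module. By Poincar\'e duality, the
component of $[c]$ in $H^1(\Pi^g,V)\otimes H^2(\bar S,\Q_l)$ is a linear map
$H^2(\bar S,\Q_l)\to H^1(\Pi^g,V)$. The graph of $\rho$ acts as $\rho^*$, and
$\varepsilon_\cC$ acts as the identity on $H^1(\bar U,H_\Q)$. Therefore this
map is zero on $P^\perp$, and on $P_\Q$ it is the injective map just
considered.

Since $V$ is absolutely irreducible and nontrivial, $c(\Pi_0)\otimes\Q$ is the
direct sum of a trivial module and $V\otimes P'$ for some subspace $P'$ of
$P_\Q$. If $P'\neq P_\Q$, there is a nonzero $x\in P_\Q$ orthogonal to $P'$.
Its image in $H^1(\Pi^g,V)$ is nonzero but restricts to zero on $\Pi_0$, and so
it comes from $H^1(\Pi^g/\Pi_0,V)$. However, $\Pi^g/\Pi_0$ is a compact open
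subgroup of $\Sp(V)$, and so this group injects into $H^1(\mathfrak{sp}(V),V)$
(Lazard 1965, V 2.4.10), which is zero by Whitehead's lemma.
\end{proof}

\begin{lemma}\label{cheb}
Let $y\in V\otimes P$. There exist a closed point $t$ of $U$, a geometric fibre
$C_{\bar t}$ over it, and an isomorphism $H\approx H^1(C_{\bar t},\Z_l)$
preserving cup products, such that the image of $y$ in
$H^3(C_{\bar t}\times\bar S,\Q_l/\Z_l)$ is generically zero.
\end{lemma}

\begin{proof}
Let $\Omega$ be the open set of $\varphi\in\Pi$ such that $\varphi-1$ is
invertible on $\Lambda_\Q$. The function
\[
\theta\colon\Omega\to\Lambda_\Q,\qquad
\theta(\varphi)=(\varphi-1)^{-1}c(\varphi),
\]
is continuous, and so it is locally constant modulo $\Lambda$. Suppose that
$\varphi$ is the Frobenius element defined by a closed point $t$ and a path
from $\bar t$ to the base point. The path identifies $H$ with
$H^1(C_{\bar t},\Z_l)$, and the restriction of $c$ to $\Gal(\F/k(t))$
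represents the class of $z_t$. All positive powers of $\varphi$ lie in
$\Omega$. According to (\ref{soule}) and (\ref{torsion}), $\theta(\varphi)$
modulo $\Lambda$ is generically zero on $C_{\bar t}\times\bar S$.

Fix one Frobenius element $\varphi_0$, let $y_0=\theta(\varphi_0)$, and choose
an integer $a\geq1$ such that $ay_0\in\Lambda$. Then
$c(\varphi_0^N)=(\varphi_0^N-1)y_0$ for all $N\geq 1$. When $N$ is sufficiently
divisible, $\varphi_0^N$ acts on $\Lambda$ by an automorphism close to $1$, and
so (\ref{kummer}) provides a $\gamma\in\Pi_0$ with
$c(\gamma)=(\varphi_0^N-1)(y/a)$. Now $\gamma\varphi_0^N$ acts on $\Lambda$ as
$\varphi_0^N$, and
\[
c(\gamma\varphi_0^N)=c(\gamma)+c(\varphi_0^N)=(\varphi_0^N-1)(y/a+y_0).
\]
Hence $\theta(\gamma\varphi_0^N)=y/a+y_0$. By the Chebotarev density theorem,
there is a Frobenius element $\varphi$ with $\theta(\varphi)\equiv y/a+y_0$
modulo $\Lambda$. Then $a\theta(\varphi)\equiv y$.
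\end{proof}

\subsection*{Proof of Proposition \ref{four}}

We first keep the notations of (\ref{pencil}). Choose $v,v'\in V\cap H$ with
$b=v\cdot v'\neq0$, and let $x,x'\in P$. On applying (\ref{cheb}) to
$l^{-n}(v\otimes x+v'\otimes x')$ and using (\ref{facts}a), we find that
$v\otimes x+v'\otimes x'$ is generically zero in
$H^3(C_{\bar t}\times\bar S,\Z/l^n)$ for some $t$. Therefore, by
(\ref{contract}),
\begin{equation}\label{wedge}
b\,(x\otimes x'-x'\otimes x)\ \text{ is generically zero in }
H^4(\bar D^4,\Z/l^n).
\end{equation}
The point $t$ depends on $n$, but $b$ does not.

Now let $C_1,\dots,C_4$ be as in the proposition. We may suppose that they have
positive genus. Let $\bar D$ be a smooth curve in $\prod C_i$ that is a
complete intersection of ample divisors. It has a model $D$ with a rational
point over some finite field. The map
$\bigoplus H^1(C_i,\Q_l)\to H^1(\bar D,\Q_l)$ is injective, and so the
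projections $f_i\colon\bar D\to C_i$ are finite and the dual map $(f_{i*})_i$
is surjective. Thus there are an integer $m\geq1$ and classes
$d_i\in H^1(\bar D,\Z_l)$ such that $f_{i*}d_i=ma_i$ and $f_{j*}d_i=0$ for
$j\neq i$. Take $x=d_1\otimes d_2$ and $x'=d_3\otimes d_4$ in (\ref{wedge}),
and push forward by the finite map $f_1\times\dots\times f_4$. We find that
$bm^4\,a_1\otimes\dots\otimes a_4$ is generically zero modulo $l^n$ for all
$n$. By (\ref{facts}a) it is zero in $H^4(L,\Z_l)$, where $L$ is the function
field of $\prod C_i$. As this group is torsion-free,
$a_1\otimes\dots\otimes a_4$ is itself zero in it. \qed

\begin{notes}
The use of monodromy and the Chebotarev theorem to produce torsion cycles with
prescribed Abel--Jacobi invariants is due to Schoen (1995, 1999). Building on
his work, Scavia and Suzuki (2026) prove the analogue of (\ref{four}) in degree
$3$ for the cube of the Fermat cubic; see (\ref{six}). Lemma \ref{torsion} is a
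form of the comparison between the class map and Bloch's map
(Colliot-Th\'el\`ene, Sansuc, and Soul\'e 1983), and the proof of
(\ref{kummer}) is the usual one in Kummer theory (cf.\ Ribet 1979). It is
essential that the curves be defined over $\F$: Gabber showed that such
products do not vanish for sufficiently general curves (appendix to
Colliot-Th\'el\`ene 2002).
\end{notes}

\section{Products of divisors}

\subsection*{Vanishing of the class}

\begin{lemma}\label{geom}
Let $C_1,\dots,C_4$ be curves over $\F$ with product $X$, and let $L$ be a
field containing $\F$. For any divisors $D_i$ of degree zero on $(C_i)_L$, the
class of $D_1\times\dots\times D_4$ in $H^8(X_L,\Z_l(4))$ is zero.
\end{lemma}

\begin{proof}
By the K\"unneth formula,
$H^*(X_L,\Z/l^n)\simeq H^*(X,\Z_l)\otimes H^*(L,\Z/l^n)$. From (\ref{milnor})
and (\ref{facts}a) we deduce that
$H^*(X_L,\Z_l)\simeq H^*(X,\Z_l)\otimes H^*(L,\Z_l)$, which is torsion-free. We
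may therefore replace $L$ with a finite extension, and then, by linearity,
suppose that $D_i=[P_i]-[o_i]$ with $P_i\in C_i(L)$ and $o_i\in C_i(\F)$. The
divisor class of $D_i$ is the pull-back by $\mathrm{id}\times P_i$ of
$\Delta-o_i\times C_i-C_i\times o_i$, whose cohomology class lies in
$H^1(C_i,\Z_l)\otimes H^1(C_i,\Z_l)$. Hence the class of the product is a finite
sum of terms
\[
a\otimes(P_1,\dots,P_4)^*(a_1\otimes\dots\otimes a_4),\qquad
a\in H^4(X,\Z_l),\quad a_i\in H^1(C_i,\Z_l).
\]
The second factor is zero modulo every $l^n$ by (\ref{four}) and
(\ref{facts}b), and so it is zero by (\ref{facts}a).
\end{proof}

The lemma becomes false when $\F$ is replaced by a finite field (see
\ref{survive}). What remains true is a consequence of the next observation.

\begin{lemma}\label{square}
For any noetherian $k$-scheme $Y$, the product of two elements of the kernel of
$H^*(Y,\Z_l(*))\to H^*(\bar Y,\Z_l(*))$ is zero.
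\end{lemma}

\begin{proof}
Let $r\colon\bar Y\to Y$ be the projection, and let $T_n=\Z/l^n(i)$. The
functor $r_*$ is exact, and the stalks of $r_*r^*T_n$ are the groups of locally
constant functions $G\to\Z/l^n$, that is, of periodic functions on $\Z$. The
sequence
\[
0\to T_n\to r_*r^*T_n\xrightarrow{\ \sigma-1\ }r_*r^*T_n\to0
\]
is exact, because the partial sums of a function of period $m$ have period
$ml^n$. As $n$ varies, these form an exact sequence of inverse systems, and so
there is an exact sequence
\[
H^{a-1}(\bar Y,\Z_l(i))\xrightarrow{\ \delta\ }H^a(Y,\Z_l(i))
\xrightarrow{\ r^*\ }H^a(\bar Y,\Z_l(i)).
\]
The sequence of sheaves for $i+j$ is obtained from that for $i$ by tensoring
with $\Z/l^n(j)$. Therefore $\delta(w)\cup\beta=\delta(w\cup r^*\beta)$ for
$\beta\in H^*(Y,\Z_l(j))$, and this is zero if $r^*\beta=0$.
\end{proof}

\begin{theorem}\label{eight}
Let $C_1,\dots,C_s$ be curves over $k$ with product $X$, and let $F$ be any
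field containing $k$. Let $D_i$ be a divisor of degree zero on $(C_i)_F$. If
$s\geq8$, then
\[
\cl(D_1\times\dots\times D_s)=0\quad\text{in }H^{2s}(X_F,\Z_l(s))
\]
for every $l\neq p$.
\end{theorem}

\begin{proof}
The divisors are defined over a finitely generated extension of $k$, and so we
may suppose that $F$ is finitely generated. After replacing $k$ with its
algebraic closure in $F$, we may suppose that $L=F\otimes_k\F$ is a field. By
(\ref{geom}), the pull-backs to $X_F$ of $\cl(D_1\times\dots\times D_4)$ and
$\cl(D_5\times\dots\times D_8)$ become zero on $X_L=X_F\otimes_k\F$. By
(\ref{square}), their product is zero.
\end{proof}

\subsection*{Nonvanishing of the cycle}

\begin{proposition}\label{example}
Let $E$ be an ordinary elliptic curve over $k$, let $X=E^s$ with $s\geq1$, and
let $K=k(X)$. Let $(P_1,\dots,P_s)\in X(K)$ be the generic point. Then
\[
z=([P_1]-[0])\times\dots\times([P_s]-[0])
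\]
has infinite order in $CH_0(X_K)$. If $s\geq 8$, its class in
$H^{2s}(X_K,\Z_l(s))$ is zero for all $l\neq p$.
\end{proposition}

\begin{proof}
The second statement is a case of the theorem. For the first, note that $z$ is
the generic fibre of the correspondence $Z=\prod(\Delta-E\times0)$ on
$X\times X$, which acts as the identity on
$W=H^1(\bar E,\Q_l)^{\otimes s}\subset H^s(\bar X,\Q_l)$. If $z$ were torsion,
the class of $Z$ in $H^{2s}(\bar U\times\bar X,\Q_l)$ would be zero for some
nonempty open $U\subset X$, and so $W$ would vanish on $\bar U$. The
eigenvalues of $\varpi$ on $W$ would then be divisible by $q$ (MR 1.14). But
one of them is $\alpha^s$, where $\alpha$ is a Frobenius eigenvalue of $E$, and
$\alpha$ is a unit at some prime over $p$.
\end{proof}

\begin{corollary}\label{anyfield}
Over every field $F$ of transcendence degree at least $8$ over $\F_p$, there is
an abelian variety with a zero-cycle of infinite order whose class is zero for
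all $l\neq p$.
\end{corollary}

\begin{proof}
Take $k=\F_p$ and $s=8$. The map $E\to E/\{\pm1\}=\mathbb{P}^1$ makes $K$ a
Galois extension of $K_0=\F_p(t_1,\dots,t_8)$ with group $\{\pm1\}^8$, and
$P_i$ is a $K_0$-point of a quadratic twist $E_i$ of $E$. Hence $z$ comes from
a cycle $z_0$ on $\prod E_i$, and $\cl(2^8z_0)=0$. Embed $K_0$ in $F$, and
recall that extension of the base field is injective on Chow groups modulo
torsion.
\end{proof}

\begin{remark}\label{tame}
The proof of (\ref{example}) shows that $z$ has a nonzero class in the
``tame'' cohomology $\varinjlim_UH^{2s}(U\times X,\Q_l(s))$. Thus the class is
lost in the passage from tame to continuous cohomology, and nothing here
conflicts with (TB). Kahn (2023) studies the class map by factoring it through
tame cohomology. Hypothesis (TB) does imply rational injectivity for the tame
map (see \ref{open}), but the example shows that this does not carry over to
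Jannsen's map.
\end{remark}

\begin{remark}\label{six}
Let $E$ be the Fermat cubic, let $p\equiv1\bmod 3$, and let $l>3$. Scavia and
Suzuki (2026, Theorem 1.1) prove that
$H^3_{\mathrm{nr}}(\F(E^3)/\F,\Q_l/\Z_l(2))=0$. By (\ref{facts}a), every class
in $H^3(\bar E^3,\Z/l^n)$ is then generically zero. On using this in place of
(\ref{four}), we obtain (\ref{eight}) and (\ref{example}) for the powers of
this curve, and these $l$, with $6$ in place of $8$.
\end{remark}

\section{Motives of weight at most $-8$}

\begin{plain}\label{abelian}
A motive over $k$ is of \emph{abelian type} if it is a direct summand of a
finite sum of motives $h(A)(j)$ with $A$ an abelian variety. The full Tate
conjecture holds for abelian varieties over finite fields: Milne (1999) deduced
it from the Hodge conjecture for CM abelian varieties, which is proved in
OpenAI 2026 (see Milne 2026, Theorem 3.1). By Kahn 2003, rational and numerical
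equivalence then agree on these varieties. It follows that the motives of
abelian type form a semisimple abelian category, graded by weight, and that
\[
\Hom(M,N)\otimes\Q_l\simeq\Hom_G(V(M),V(N))
\]
for $M$ and $N$ pure of abelian type. Under (TB), every motive over $k$ is of
abelian type (Milne 1994, \S2).
\end{plain}

\begin{theorem}\label{vanish}
Let $M$ be a motive of abelian type over $k$ of weight $-s$. If $s\geq8$, then
\[
\cl\colon CH(M_F)\to H^s(F,V(M))
\]
is the zero map for every field $F\supset k$ and every $l\neq p$.
\end{theorem}

\begin{proof}
We may suppose that $M$ is simple and that $F$ is finitely generated. The
Frobenius endomorphism of $M^\vee$ lies in the centre of a division algebra,
and so its eigenvalues are conjugate over $\Q$. Thus either all of them are
algebraic integers or none is.

Suppose that none is. An element of $CH(M_F)$ extends over a smooth variety $B$
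with function field $F$, and so its class comes from $H^s(B,V(M))$. The
eigenvalues of $\varpi$ on $H^*(\bar B,\Q_l)\otimes V(M)$ have the form
$\beta/\alpha$, where $\beta$ is an algebraic integer and $\alpha$ is not.
Hence $1$ is not among them, and $H^s(B,V(M))=0$.

Suppose that all are. By Honda's theorem (in the form MR 1.7), $V(M^\vee)$
embeds in $H^s(\bar A,\Q_l)$ for some abelian variety $A$ over $k$. By
(\ref{abelian}), $M^\vee$ is a direct summand of $h^s(A)$, and hence of
$h^1(A)^{\otimes s}$. Restriction to a finite extension of $F$ is injective on
$H^s(F,V(M))$, and so we are free to make finite extensions of $k$ and $F$. We
may therefore suppose that $A$ is an isogeny factor of the Jacobian of a curve
$C$ with a rational point $o$. Then $M$ is a direct summand of
$N=(h^1(C)(1))^{\otimes s}$, and it suffices to treat $N$. An element of
$CH(N_F)$ is the image of a zero-cycle on $C^s_F$ under the projector defining
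$N$. After a finite extension of $F$, it is a $\Q$-linear combination of cycles
$([P_1]-[o])\times\dots\times([P_s]-[o])$, and these have class zero by
(\ref{eight}).
\end{proof}

\begin{corollary}
Let $X$ be an abelian variety or a product of curves over $k$, or, assuming
{\rm(TB)}, any smooth projective variety over $k$. For all $F\supset k$, all
$j$, and all $l\neq p$, the kernel of $\cl$ on $CH^j(X_F)_\Q$ contains
\[
\bigoplus\nolimits_{s\geq8}CH\bigl(h^{2j-s}(X)(j)_F\bigr).
\]
\end{corollary}

\section{Motives of weight at least $-4$}

In this section, $B$ is a connected smooth variety over $k$ with generic point
$\eta$, and $B^{(r)}$ is its set of points of codimension $r$. We let $T$ be a
torsion-free lisse $\Z_l$-sheaf on $B$, and we put $T_n=T/l^n$.

\subsection*{Compatible systems of supports}

Let $N^s(B,T_n)=\varinjlim_ZH^s_Z(B,T_n)$, where $Z$ runs over the proper closed
subsets of $B$. For $s\leq4$, purity gives an exact sequence
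\begin{equation}\label{coniveau}
\bigoplus_{y\in B^{(2)}}H^{s-4}(y,T_n(-2))\to N^s(B,T_n)\to
\bigoplus_{x\in B^{(1)}}H^{s-2}(x,T_n(-1)).
\end{equation}
For $s\leq3$, it identifies $N^s(B,T_n)$ with the kernel of the residue map from
the last group to $\bigoplus_yH^{s-3}(y,T_n(-2))$. The same statements hold on
$\bar B$. They also hold for the cohomology with support in a fixed divisor,
the sums then being over the points of that divisor.

A class may be generically zero modulo each $l^n$ without being zero in
$H^s(\eta,T)$. The next lemma isolates the extra information.

\begin{lemma}\label{lift}
If $\xi\in H^s(B,T)$ maps to zero in $H^s(\eta,T)$, then there is an element
$(u_n)$ of $\varprojlim_nN^s(B,T_n)$ such that $u_n$ maps to $\xi$ modulo $l^n$
for all $n$.
\end{lemma}

\begin{proof}
Let $(I_n^\bullet)$ be an injective resolution of the inverse system $(T_n)$.
Each $I_n^\bullet$ is an injective resolution of $T_n$ (Jannsen 1988, 1.1), and
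so we have an exact sequence of inverse systems of complexes
\[
0\to\varinjlim_Z\Gamma_Z(B,I_n^\bullet)\to\Gamma(B,I_n^\bullet)\to
\varinjlim_Z\Gamma(B\smallsetminus Z,I_n^\bullet)\to0 .
\]
The last complex represents $R\Gamma(\eta,T_n)$. On applying $R\varprojlim_n$,
we see that $\xi$ comes from $H^s$ of $R\varprojlim_n$ of the first complex,
and this group maps to $\varprojlim_nN^s(B,T_n)$.
\end{proof}

\begin{lemma}\label{eigen}
Let $x$ be a point of a $k$-variety, and let $\bar x=\Spec(k(x)\otimes_k\F)$.
If $j\leq2$, then the eigenvalues of $\varpi$ on any finitely generated
$\varpi$-stable $\Z_l$-submodule $W$ of $H^j(\bar x,\Z_l)$ are algebraic
integers.
\end{lemma}

\begin{proof}
We use induction on $j$, the groups being zero for $j<0$. Let $D$ be a smooth
variety with generic point $x$. By (\ref{coniveau}) with $s=j+1$, the sequence
\[
H^j(\bar D,\Z/l^n)\to H^j(\bar x,\Z/l^n)\to
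\prod_{y\in D^{(1)}}H^{j-1}(\bar y,\Z/l^n(-1))
\]
is exact. As the groups at left are finite, it stays exact in the limit over
$n$, and (\ref{facts}a) identifies the limits with the $\Z_l$-cohomology
groups. Let $W_0$ be the kernel of the residue map on $W$. It is a subquotient
of $H^j(\bar D,\Z_l)$, and so its eigenvalues are algebraic integers. The
quotient $W/W_0$ has finite rank and embeds in a product of the torsion-free
modules $H^{j-1}(\bar y,\Z_l)(-1)$. It therefore embeds in a finite subproduct,
and we can apply the induction hypothesis to its projections.
\end{proof}

\begin{proposition}\label{survive}
Let $V$ be a continuous $\Q_l$-representation of $G$ such that no eigenvalue of
$\varpi$ on $V^\vee$ is divisible by $q$, and let $s\leq4$. If $\xi\in H^s(B,V)$
maps to zero in $H^s(\eta,V)$, then its image $\bar\xi$ in
$H^s(\bar B,\Q_l)\otimes V$ is zero.
\end{proposition}

\begin{proof}
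Choose a stable lattice $T$ in $V$. After multiplying $\xi$ by a nonzero
integer, we may suppose that it lies in $H^s(B,T)$ and maps to zero in
$H^s(\eta,T)$. Let $(u_n)$ be as in (\ref{lift}), and let $\bar u_n$ be the
image of $u_n$ in $N^s(\bar B,T_n)$. For $x\in B^{(1)}$, the components of the
$\bar u_n$ at $\bar x$ form a $G$-invariant element of
$H^{s-2}(\bar x,\Z_l)\otimes T(-1)$, that is, an equivariant map
\[
T^\vee(1)\to H^{s-2}(\bar x,\Z_l).
\]
No eigenvalue of $\varpi$ on the source is an algebraic integer, and the target
is torsion-free. Hence the map is zero by (\ref{eigen}).

It follows that each $\bar u_n$ comes from the first term of (\ref{coniveau}).
When $s\leq3$ this term is zero, and we are done. When $s=4$, let $R$ be the
submodule of $H^4(\bar B,\Z_l)$ spanned by the classes of the subvarieties of
codimension $2$. We have shown that $\bar\xi$ lies in $R\otimes T$ modulo $l^n$
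for all $n$, and so it lies in $R\otimes T$. The eigenvalues of $\varpi$ on
$R_\Q$ are $q^2$ times roots of unity, and so $(R_\Q\otimes V)^G=0$.
\end{proof}

For example, when $s=4$ the cycle in (\ref{example}) has a nonzero class over
$K$, although by (\ref{geom}) its class over $K\otimes_k\F$ is zero. For
nonconstant sheaves we lose one degree.

\begin{proposition}\label{three}
Suppose that $T\otimes\Q$ is pure of weight $-s$, where $s\leq3$. If
$\xi\in H^s(B,T)$ maps to zero in $H^s(\eta,T)$, then it vanishes on a nonempty
open subset of $B$.
\end{proposition}

\begin{proof}
Let $(u_n)$ be as in (\ref{lift}). For $x\in B^{(1)}$, let $u_{n,x}$ be the
component of $u_n$ at $x$, and let $D_x$ be the closure of $x$. For
$y\in B^{(2)}$, the residues at $y$ of the $u_{n,x}$ form an element of
$\varprojlim H^{s-3}(y,T_n(-2))$. This group is zero: that is clear for $s<3$,
and for $s=3$ it equals $H^0(y,T(-2))$, where $T(-2)$ is torsion-free of weight
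$1$. Therefore $(u_{n,x})_n$ is an element of
$\varprojlim H^s_{D_x}(B,T_n)$. Its image $\xi_x$ in $H^s(B,T)$ vanishes off
$D_x$. For each $n$, only finitely many $u_{n,x}$ are nonzero, and so $\xi$ is
congruent modulo $l^n$ to a finite sum of the $\xi_x$. Submodules of the
finitely generated $\Z_l$-module $H^s(B,T)$ are closed. Hence $\xi$ is a finite
$\Z_l$-linear combination of the $\xi_x$.
\end{proof}

\subsection*{Injectivity of the class map}

The next lemma is well known.

\begin{lemma}\label{open}
Assume {\rm(TB)}. For every smooth quasi-projective variety $W$ over $k$, the
map $CH^j(W)\otimes\Q_l\to H^{2j}(\bar W,\Q_l(j))$ is injective.
\end{lemma}

\begin{proof}
For projective $W$, this follows from the equality of rational and numerical
equivalence. In general, pull-back by a smooth alteration is injective on
rational Chow groups, and so by de Jong 1996 we may suppose that
$W=Y\smallsetminus Z$ with $Y$ smooth and projective. Let
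$z\in CH^j(Y)\otimes\Q_l$ have class zero on $\bar W$. Its class then lies in
the image of the Gysin map from a disjoint union $\tilde Z$ of smooth
alterations of the components of $Z$ (MR 1.14). Under (TB) the Frobenius maps
are semisimple (MR, \S1), and so it is the image of a Tate class, hence of an
algebraic class, on $\tilde Z$. By the projective case, $z$ is supported on
$Z$.
\end{proof}

\begin{theorem}\label{inject}
Assume {\rm(TB)}, and let $F$ be a finitely generated extension of $k$ of
transcendence degree $d$. The class map is injective on each of the following
spaces:
\begin{enumerate}
\item[\rm(a)] $CH(M_F)\otimes\Q_l$, for $M$ a motive over $k$ of weight $-s$
with $s\leq4$;
\item[\rm(b)] $CH^j(X_F)\otimes\Q_l$, for $X$ smooth and projective over $k$,
if $d\leq4$;
\item[\rm(c)] $CH^j(X)\otimes\Q_l$, for $X$ smooth and projective over $F$, if
$d\leq3$.
\end{enumerate}
\end{theorem}

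\begin{proof}
(a) Let $M=(X,\pi,j)$, and let $z$ be in the kernel. After a finite extension,
we may suppose that $F$ is the function field of a smooth projective $B$. Extend
$z$ to an element of $\pi CH^j(X\times B)\otimes\Q_l$. Its class on
$\bar X\times\bar B$ is an equivariant map
\[
\bar\xi\colon V(M)^\vee\to H^s(\bar B,\Q_l).
\]
Write $V(M)^\vee=W'\oplus W''$, where all the eigenvalues on $W'$, and none of
those on $W''$, are divisible by $q$. By (\ref{survive}), $\bar\xi$ is zero on
$W''$. By the generalized Tate conjecture, which follows from (TB) (MR 1.10),
$\bar\xi(W')$ vanishes on $\bar U$ for some nonempty open $U\subset B$. Now
(\ref{open}) shows that $z$ is zero on $X\times U$.

(b) Apply (a) to the motives $h^{2j-s}(X)(j)$ with $s\leq4$. For $s>4$, we have
$H^s(\bar U,\Q_l)=0$ when $U$ is affine of dimension $d$, and so
$CH(h^{2j-s}(X)(j)_F)=0$ by (\ref{open}).

(c) Let $z$ be in the kernel. Extend $X$ to a smooth projective morphism
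$f\colon\cX\to B$ with $B$ smooth and affine, and extend $z$ to $\cX$. The hard
Lefschetz theorem gives an isomorphism
$Rf_*\Q_l\approx\bigoplus R^if_*\Q_l[-i]$ (Deligne 1968, 1980), and hence a
decomposition
\[
H^{2j}(\cX,\Q_l(j))\approx\bigoplus\nolimits_sH^s(B,R^{2j-s}f_*\Q_l(j))
\]
compatible with pull-back to $\eta$, to $\bar B$, and to open subsets. The
$s$th sheaf is pure of weight $-s$, and each component $\xi_s$ of the class of
$z$ vanishes at $\eta$. By (\ref{three}), after shrinking $B$ we have $\xi_s=0$
for $s\leq3$. For $s>3$, $\xi_s$ vanishes on $\bar B$ because $B$ is affine of
dimension at most $3$. Thus the class of $z$ is zero on $\bar\cX$, and
(\ref{open}) applies.
\end{proof}

\section{The ring of correspondences at the generic point}

Let $X$ be a connected smooth projective variety of dimension $n$ over $k$ with
function field $K$. The ring introduced by Beilinson (2002) is
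\[
A(X)=\varinjlim\nolimits_UCH^n(U\times U)_\Q ,
\]
the limit being over the nonempty open subsets of $X$. It is a quotient of
$CH_0(X_K)_\Q$. Under (TB), $A(X)\otimes\Q_l$ is the algebra of
Frobenius-equivariant endomorphisms of the part of $H^n(\bar X,\Q_l)$ whose
eigenvalues are not divisible by $q$ (MR 6.8). Let $A(X)_l^0$ be the set of
elements of $A(X)$ that can be represented by a zero-cycle on $X_K$ whose class
in $H^{2n}(X_K,\Q_l(n))$ is zero.

\begin{theorem}\label{ring}
Let $l\neq p$.
\begin{enumerate}
\item[\rm(a)] If $n\geq8$ and $h(X)$ is of abelian type, then $A(X)_l^0=A(X)$.
\item[\rm(b)] Assume {\rm(TB)}. For every $X$,
\[
A(X)_l^0=\begin{cases}0&\text{if }n\leq4,\\ A(X)&\text{if }n\geq8.\end{cases}
\]
\end{enumerate}
\end{theorem}

\begin{proof}
(a) We have $CH_0(X_K)_\Q=\bigoplus_sCH(h^{2n-s}(X)(n)_K)$. Let $Y$ be an
effective ample divisor on $X$, and let $s<n$. Multiplication by $[Y]^{n-s}$ is
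a morphism $h^s(X)(s)\to h^{2n-s}(X)(n)$. It is an isomorphism on cohomology,
and hence an isomorphism by (\ref{abelian}). Thus the summands with $s<n$
consist of cycles supported on $Y_K$, and they map to zero in $A(X)$. The class
map is zero on the remaining summands by (\ref{vanish}).

(b) The first case follows from (\ref{inject}b), and the second from (a) and
(\ref{abelian}).
\end{proof}

We do not know at which of the dimensions $5,6,7,8$ the change takes place.
Remark \ref{six} shows that $A(X)_l^0$ can be nonzero in dimension $6$.

\end{document}
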